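\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\EOEx}{\hspace*{0pt}\hfill$\triangleleft$}

\title[Commutant lifting on the polydisk]{Commutant lifting for rational inner functions on the polydisk}
\author{Claude}
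\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Sarason's commutant lifting theorem holds, up to a constant, for every rational inner function on the polydisk $\D^d$, whatever its singularities on the torus. In degree $n$ the constant is $O((\log n)^{d-1})$, and on the bidisk this is the exact order of growth. Consequently, a function on the zero set of a rational inner function has a bounded analytic extension if and only if its one variable Pick problems on coordinate disks are uniformly solvable. Also, the corona theorem holds for every pair of bounded functions one of which is rational inner. On an arbitrary algebraic hypersurface the same Pick condition gives an extension lying in every $H^r$, $r<\infty$, but an example shows that there may be no bounded one.
\end{abstract}

\maketitle

\section{Introduction}

Suppose $q\in\C[z_1,\dots,z_d]$ has no zeros on the polydisk $\D^d$, and $p$ is a polynomial with $|p|=|q|$ on the torus $\T^d$, such as the reflection of $q$. If $p$ and $q$ have degree at most $n\geq1$ in each variable, we call $\theta=p/q$ a \emph{rational inner function of degree at most $n$}. Every inner function which is rational has this form (see Rudin \cite{Ru}). Attached to $\theta$ are the space
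\[
\K_\theta=H^2(\D^d)\ominus\theta H^2(\D^d),
\]
the orthogonal projection $P_\theta$ onto it, and the compressed shifts $S_jh=P_\theta(z_jh)$. Each $F\in H^\infty(\D^d)$ gives an operator $F(S)h=P_\theta(Fh)$ on $\K_\theta$ which commutes with $S_1,\dots,S_d$.

For $d=1$, Sarason \cite{Sa} proved that every operator $X$ commuting with the compressed shift equals $F(S)$ for some $F$ with $\|F\|_\infty=\|X\|$. This theorem contains the interpolation theorems of Pick and Carath\'eodory. In two variables it cannot hold as stated.

\begin{example}\label{logexample}
Let $d\geq2$, $\theta=z_2^n$, and on $\T^d$ put
\[
\phi=\sum_{k=1}^n\frac{(z_1\bar z_2)^k}{k},\qquad f=\theta\phi,\qquad X=f(S).
\]
For $h\in H^2$, the function $\bar\theta P_\theta(fh)$ is the part of $\phi h$ with negative frequencies in $z_2$. That part does not change if $\phi$ is replaced by $\phi-\bar\phi$. The partial sums of $\sum k^{-1}\sin kt$ are bounded by $2$, so $\|X\|\leq4$.

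If $F(S)=X$, then $F-f$ is a multiple of $z_2^n$, and the homogeneous part of $F$ of degree $n$ is $z_2^n(\phi+c)$ for a constant $c$. Comparing the points $z_1=\pm z_2$ gives
\[
\|F\|_\infty\geq\|\phi+c\|_\infty\geq\sum_{k\leq n,\ k\text{ odd}}\frac1k\geq\frac12\log(n+1).
\]
\EOEx
\end{example}

Here $\theta$ is as smooth as possible. One might expect worse from a function like $(2z_1z_2-z_1-z_2)/(2-z_1-z_2)$, whose zero set runs into the torus. In three or more variables the singular set can have positive dimension, and the sums of squares formula which governs the two variable theory (see Knese \cite{Kn}) is false in general. Our main theorem says that the singularities cost nothing and that the degree costs only logarithms. A matrix version appears as Theorem \ref{mainfull}.

\begin{theorem}\label{main}
Let $\theta$ be a rational inner function on $\D^d$ of degree at most $n$. If a bounded operator $X$ on $\K_\theta$ commutes with $S_1,\dots,S_d$, then $X=F(S)$ for some $F\in H^\infty(\D^d)$ with
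\[
\|F\|_\infty\leq C_d\,\big(\log(n+2)\big)^{d-1}\,\|X\|.
\]
The constant $C_d$ depends only on $d$.
\end{theorem}

Thus the commutant of the compressed shifts is isomorphic to $H^\infty/\theta H^\infty$. By Example \ref{logexample} the estimate has the right order for $d=2$. We do not know the best exponent for $d\geq3$.

\begin{remark}
Earlier lifting theorems on the polydisk ask more of $X$ than boundedness. Ball-Li-Timotin-Trent \cite{BLTT} characterize the operators with a lift in the Schur-Agler class by a decomposition of Agler type. Deepak-Sarkar \cite{DS} characterize those with a contractive lift by the norm of a functional on a subspace of $L^1$. Cotlar-Sadosky \cite{CS} showed that a ``big'' Hankel operator is bounded exactly when its symbol solves a Nehari problem in each variable separately. Bakonyi-Timotin \cite{BT} and Ferguson \cite{Fe} then exhibited bounded big Hankel operators with no bounded symbol, and Example \ref{logexample} is a finite form of their phenomenon. In this language, we prove that Nehari's theorem does hold for all symbols $f/\theta$ with $f\in H^2$.
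\end{remark}

Our first application is to bounded analytic extension.

\begin{notation}\label{picknotation}
Let $p$ be a nonzero polynomial and let $f$ be holomorphic on $\D^d$. We write $F\equiv f\pmod p$ if $(F-f)/p$ is holomorphic. A \emph{coordinate disk} is obtained from $\D^d$ by fixing all variables but one. On each coordinate disk where $p$ is not identically zero, take the least supremum norm of a one variable function congruent to $f$ modulo $p$. We let $[f]_p$ be the supremum of these numbers.
\end{notation}

If $p$ has simple zeros $\lambda_1,\dots,\lambda_m$ on a coordinate disk and $f$ takes the values $c_1,\dots,c_m$ there, the number in question is at most $1$ precisely when the Pick matrix
\[
\left(\frac{1-c_i\bar c_k}{1-\lambda_i\bar\lambda_k}\right)_{i,k=1}^m
\]
is positive semi-definite. Clearly $[f]_p\leq\|F\|_\infty$ whenever $F\equiv f$.

\begin{theorem}\label{pickthm}
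Let $\theta=p/q$ be a rational inner function of degree at most $n$, and let $f$ be holomorphic on $\D^d$ with $[f]_p<\infty$. Then there is a holomorphic $F\equiv f\pmod p$ with
\[
\|F\|_\infty\leq C_d\,\big(\log(n+2)\big)^{d-1}\,[f]_p.
\]
\end{theorem}

\begin{remark}
Suppose $p$ has no repeated factors, and let $V$ be its zero set in $\D^d$. By Cartan's theorem every holomorphic function on $V$ is the restriction of some $f$, and congruence modulo $p$ is equality on $V$. So Theorem \ref{pickthm} describes $H^\infty(\D^d)|_V$ by means of Pick matrices of size at most $n$. The extension theorem of Alexander \cite{Al} requires $V$ to stay away from the torus, and those of Henkin-Polyakov \cite{HP} and Adachi-Andersson-Cho \cite{AAC} require transversality. Knese \cite{Kn} allows boundary singularities for distinguished varieties in $\D^2$, and obtains an extension whose growth is controlled by a rational function.
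\end{remark}

The second application is a corona theorem in which one generator is an arbitrary bounded function.

\begin{corollary}\label{corona}
Let $\theta$ be a rational inner function of degree at most $n$. If $f\in H^\infty(\D^d)$, $\|f\|_\infty\leq1$, and $|f|+|\theta|\geq\delta>0$ on $\D^d$, then $fG_1+\theta G_2=1$ for some $G_1,G_2\in H^\infty(\D^d)$ of norm at most $C(d,\delta)(\log(n+2))^{d-1}$.
\end{corollary}

It is natural to ask what survives when $p$ is not the numerator of an inner function. The answer is that a logarithm appears, this time in the growth of $F$.

\begin{theorem}\label{generalthm}
Let $p$ be any polynomial of degree at most $n$ in each variable, with $\max_{\T^d}|p|=1$. If $[f]_p\leq1$, there is a holomorphic $F\equiv f\pmod p$ with
\[
|F(z)|\leq C(n,d)\left(\log\frac{e}{|p(z)|}\right)^d,\qquad z\in\D^d.
\]
In particular $F\in H^r(\D^d)$ for every $r<\infty$.
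\end{theorem}

\begin{theorem}\label{counterthm}
On the hypersurface
\[
V=\{z\in\D^5:(z_1-z_2)(z_3-z_4)+(1-z_5)z_2z_4=0\}
\]
there is a bounded holomorphic function with no bounded holomorphic extension to $\D^5$.
\end{theorem}

The polynomial in Theorem \ref{counterthm} has degree one in each variable, so $[f]_p\leq\sup_V|f|$. Hence $F$ cannot in general be taken bounded in Theorem \ref{generalthm}.

\section{Outline}

Section \ref{prelim} collects standard facts about Hankel operators and Fourier multipliers. The main idea is in Section \ref{logder}. Because $q$ has no zeros, the functions $g_j=n-z_j\partial_jq/q$ have positive real part, and they yield a holomorphic partition of unity on $\D^d$. Once a symbol $f/\theta$ is multiplied by one member of this partition, its negative frequencies in each variable are concentrated in $O(\log n)$ dyadic blocks. The Riesz projections then do little harm, and in Section \ref{sec:main} we add up the pieces. Holomorphic cut-off functions of this general kind go back to Jones \cite{Jo} and Bourgain \cite{Bo} in one variable.

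Section \ref{sec:general} proves Theorem \ref{generalthm} and is independent of the preceding sections. The two results are combined in Section \ref{sec:apps} to prove Theorem \ref{pickthm} and Corollary \ref{corona}. Section \ref{sec:counter} contains the counterexample, and Section \ref{sec:questions} some open problems.

\section{Preliminaries}\label{prelim}

We assume $d\geq2$. Through Section \ref{sec:main}, $C$ denotes a constant depending only on $d$, and $L=\log(n+2)$. Functions may be matrix valued, of any fixed size. We use the operator norm in $L^\infty$ and the trace norm in $L^1$, with the pairing
\[
\langle\phi,v\rangle=\int_{\T^d}\tr(\phi v^*)\,d\sigma,
\]
where $\sigma$ is normalized Lebesgue measure.

\begin{notation}\label{projnotation}
Let $P_j$ be the projection of $L^2(\T^d)$ onto the functions with no negative frequencies in $z_j$, and let $Q_j=1-P_j$. Then $P=P_1\cdots P_d$ projects onto $H^2$. For $I\subset\{1,\dots,d\}$ put $Q_I=\prod_{j\in I}Q_j$. The range of $P_j$ is invariant under multiplication by $H^\infty(\D^d)$.

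When a variable $z_j$ has been singled out, we write it first and denote the others by $\zeta'$. For $\phi\in L^2$ put
\[
\dist_j\phi=\operatorname*{ess\,sup}_{\zeta'\in\T^{d-1}}\ \inf_{h\in H^2(\T)}\|\phi(\cdot,\zeta')-h\|_\infty.
\]
The big Hankel operator is defined on vector polynomials by $\Gamma_\phi h=(1-P)(\phi h)$.
\end{notation}

The next lemma is part of the theorem of Cotlar-Sadosky \cite{CS}. It rests on the Nehari-Page theorem \cite{Pa}: in one variable, $\|\Gamma_\phi\|=\inf_{h\in H^2}\|\phi-h\|_\infty$.

\begin{lemma}\label{slicelemma}
For $\phi\in L^2$ we have $\dist_j\phi\leq\|\Gamma_\phi\|$. If $\dist_j\phi\leq1$, there is $b\in L^\infty$ with $\|b\|_\infty\leq1$ and $Q_j(\phi-b)=0$.
\end{lemma}

\begin{proof}
We have $\|Q_j(\phi h)\|_2\leq\|\Gamma_\phi\|\|h\|_2$ for polynomials $h$. Since $Q_j$ commutes with multiplication by functions of $\zeta'$, this remains true for $h=h_1(z_j)h_2(\zeta')$, where $h_1$ is a vector polynomial and $h_2$ is any trigonometric polynomial. Let $|h_2|^2$ run through translates of Fej\'er kernels and $h_1$ through a countable dense set. We find that for almost every $\zeta'$ the Hankel operator of $\phi(\cdot,\zeta')$ has norm at most $\|\Gamma_\phi\|$, and the first claim follows from Nehari-Page.

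If $\dist_j\phi\leq1$, integrating first in $z_j$ gives $|\langle\phi,v\rangle|\leq\|v\|_1$ for all trigonometric polynomials $v$ with $P_jv=0$. The Hahn-Banach theorem provides $b$.
\end{proof}

We use the customary dyadic decomposition on $\T$ (see Peller \cite{Pe}). For $k\geq-1$ let $v_k(m)$ be $1$ for $|m|\leq2^k$, $0$ for $|m|\geq2^{k+1}$, and linear in between. For $k\geq0$ let $w_k=v_k-v_{k-1}$, and let $\Delta_k$ be the Fourier multiplier with symbol $w_k(m)$ for $m<0$ and $0$ for $m\geq0$. We write $\Delta_k^j$ when it acts in the variable $z_j$. Then $Q_j=\sum_k\Delta_k^j$ on $L^2$.

\begin{lemma}\label{multlemma}
On $L^\infty$, the operator $\Delta_k^j$ has norm at most $3/2$. If $J$ is a finite set of consecutive nonnegative integers, there is a Fourier multiplier $W_j$ in the variable $z_j$ such that, on $L^\infty$,
\[
\|W_j\|\leq6,\qquad\|P_jW_j\|\leq\tfrac32(|J|+2),\qquad(1-W_j)\Delta_k^j=0\ \text{ for }k\in J.
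\]
\end{lemma}

\begin{proof}
For $k\geq1$, each half of $w_k$ is a shifted Fej\'er triangle plus one half of another, so its kernel has $L^1$ norm at most $3/2$. For $k=0$ each half is a single frequency. Let $W_j$ have symbol $\sum w_k$, summed over the $k\geq0$ within distance one of $J$. This sum telescopes to a difference of two of the $v_k$, and these de la Vall\'ee Poussin kernels have $L^1$ norm at most $3$. The symbol equals $1$ on the support of $w_k$ for $k\in J$, and $P_jW_j$ is a sum of at most $|J|+2$ positive halves.
\end{proof}

\section{The logarithmic derivative of a polynomial with no zeros}\label{logder}

Fix a rational inner function $\theta=p/q$ of degree at most $n$, and define
\begin{equation}\label{def:g}
g_j=n-\frac{z_j\,\partial_jq}{q},\qquad j=1,\dots,d.
\end{equation}

\begin{lemma}\label{glemma}
On $\D^d$ we have $\re g_j\geq1/2$. For almost every $\zeta'\in\T^{d-1}$, the function $B=\theta(\cdot,\zeta')$ is a Blaschke product of degree at most $n$, the function $g=g_j(\cdot,\zeta')$ is holomorphic on $\D$ with positive real part, and
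\begin{equation}\label{gbounds}
|B'(\lambda)|\leq2|g(\lambda)|,\qquad|g(\lambda)|\leq\frac{n}{1-|\lambda|}\qquad(\lambda\in\D).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta'\in\D^{d-1}$, or else let $\zeta'\in\T^{d-1}$ with $q(0,\zeta')\neq0$. Then $q(\cdot,\zeta')$ has no zeros in $\D$; in the second case this is Hurwitz's theorem. So
\[
q(\lambda,\zeta')=q(0,\zeta')\prod_{l=1}^n(1-\bar a_l\lambda),\qquad g(\lambda)=\sum_{l=1}^n\frac1{1-\bar a_l\lambda},
\]
with $|a_l|\leq1$, some possibly zero. This gives the upper bound for $|g|$, as well as
\begin{equation}\label{realpart}
2\re g(\lambda)=n+\sum_{l=1}^n\frac{1-|a_l\lambda|^2}{|1-\bar a_l\lambda|^2}.
\end{equation}

For $\zeta'\in\T^{d-1}$ the function $B$ is rational of degree at most $n$, has no poles in $\D$, and is unimodular on $\T$. Thus it is a Blaschke product, and by the product rule
\[
|B'(\lambda)|\leq\sum_{B(a)=0}\frac{1-|a|^2}{|1-\bar a\lambda|^2}.
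\]
Zeros at the origin contribute at most $n$. Any other zero $a$ gives a pole of $B$ at $1/\bar a$, so it occurs among the $a_l$ with at least the same multiplicity. Comparing with \eqref{realpart} gives $|B'|\leq2\re g$.
\end{proof}

For $s>0$ and $\re g>0$ put
\begin{equation}\label{def:kappa}
\kappa_s(g)=\frac{sg}{(s+g)^2}.
\end{equation}
Since $|s+g|\geq\max(s,|g|)$, we have
\begin{equation}\label{kappafacts}
|\kappa_s(g)|\leq\min\Big(\frac s{|g|},\frac{|g|}s\Big),\quad
\int_0^\infty|\kappa_s(g)|\frac{ds}s\leq2,\quad
\int_0^\infty\kappa_s(g)^2\frac{ds}s=\frac16.
\end{equation}
The last formula is a beta integral for $g>0$, and it holds in general by analytic continuation.

\begin{example}
For $q=2-z_1-z_2$ and $n=1$ we get $g_1=(2-z_2)/q$. When $s$ is large, $\kappa_s(g_1)$ is a bounded rational function concentrated where $|q|$ is about $1/s$. These functions separate the infinitely many scales at which the zero set of $\theta$ approaches the point $(1,1)$.
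\EOEx
\end{example}

The following one variable estimate is the key to the main theorem. Set
\begin{equation}\label{def:delta}
\delta_k(s)=\min\Big\{1,\ \frac s{2^k},\ \Big(\frac{n^32^k}s\Big)^{1/2}\Big\}.
\end{equation}

\begin{prop}\label{keyprop}
Let $B$ be a Blaschke product of degree at most $n$, and let $g$ be holomorphic on $\D$ with positive real part and satisfy \eqref{gbounds}. If $u\in H^\infty(\D)$, $\|u\|_\infty\leq1$, and $s>0$, then $\psi=\bar Bu\,\kappa_s(g)$ satisfies
\[
\|\Delta_k\psi\|_{L^\infty(\T)}\leq C\delta_k(s)\qquad(k\geq0).
\]
\end{prop}

\begin{proof}
As $|\psi|\leq1$, the bound by a constant follows from Lemma \ref{multlemma}. The formula for $\psi$ makes sense inside the disk, where $\dbar\psi=\overline{B'}u\,\kappa_s(g)$. By \eqref{gbounds} and \eqref{kappafacts},
\begin{equation}\label{twobounds}
|\dbar\psi(\lambda)|\leq2s\qquad\text{and}\qquad
|\dbar\psi(\lambda)|\leq|B'(\lambda)|\Big(\frac{n}{s(1-|\lambda|)}\Big)^{1/2}.
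\end{equation}
Fix $\zeta\in\T$ and let $E(\lambda)=\sum_{m\geq1}w_k(m)\bar\zeta^m\lambda^{m-1}$. Applying Stokes' theorem on disks of radius tending to $1$,
\[
\Delta_k\psi(\zeta)=\frac1{2\pi i}\int_\T\psi E\,d\lambda=\frac1\pi\int_\D(\dbar\psi)E\,dA.
\]
The polynomial $E$ vanishes to order $N=\lfloor2^{k-1}\rfloor$ at $0$. On the circle $|\lambda|=r$, therefore, $|E|$ has mean at most $\frac32r^N$ and maximum at most $2^kr^N$. The first bound in \eqref{twobounds} gives
\[
|\Delta_k\psi(\zeta)|\leq6s\int_0^1r^N\,dr\leq\frac{12s}{2^k}.
\]
The mean of $|B'|$ on $|\lambda|=r$ is at most its mean on $\T$, which is the degree of $B$. So the second bound gives
\[
|\Delta_k\psi(\zeta)|\leq2^{k+1}n\Big(\frac ns\Big)^{1/2}\int_0^1\frac{r^N\,dr}{(1-r)^{1/2}}\leq C\Big(\frac{n^32^k}s\Big)^{1/2}.\qedhere
\]
\end{proof}

The numbers $\delta_k(s)$ decay geometrically on both sides of the window
\[
J(s)=\{k\geq0:s/n^3\leq2^k\leq s\},
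\]
which has at most $CL$ elements. Hence
\begin{equation}\label{sums}
\sum_{k\geq0}\delta_k(s)^{1/d}\leq CL,\qquad\sum_{k\notin J(s)}\delta_k(s)^{1/d}\leq C.
\end{equation}

\section{Proof of the main theorem}\label{sec:main}

We first prove the theorem in its Nehari form.

\begin{theorem}\label{nehari}
Let $\theta$ be a rational inner function of degree at most $n$. Suppose $\phi\in L^2(\T^d)$, $\theta\phi\in H^2$, and $\dist_j\phi\leq1$ for $j=1,\dots,d$. Then there is $\beta\in L^\infty$ with $\phi-\beta\in H^2$ and $\|\beta\|_\infty\leq CL^{d-1}$.
\end{theorem}

\begin{proof}
By Lemma \ref{slicelemma} choose $b_j$ with $\|b_j\|_\infty\leq1$ and $Q_j(\phi-b_j)=0$. For $s\in(0,\infty)^d$ define
\begin{equation}\label{def:Phi}
\Phi_s=\prod_{j=1}^d\kappa_{s_j}(g_j).
\end{equation}
By Lemma \ref{glemma} this is a rational function, holomorphic and bounded by $1$ on $\D^d$. We will solve the problem for each $\psi=\Phi_s\phi$ and then integrate in $s$.

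\emph{Step 1: the negative frequencies of $\psi$.} The function $\theta b_j=\theta\phi-\theta(\phi-b_j)$ lies in the range of $P_j$. So does
\[
u=\theta b_j\prod_{i\neq j}\kappa_{s_i}(g_i),
\]
and $\|u\|_\infty\leq1$. Thus $u(\cdot,\zeta')$ is in the unit ball of $H^\infty(\D)$ for almost every $\zeta'$. Also
\[
Q_j\psi=Q_j(\Phi_sb_j)=Q_j\big(\bar\theta u\,\kappa_{s_j}(g_j)\big).
\]
Applying Proposition \ref{keyprop} for each such $\zeta'$, we get $\|\Delta_k^j\psi\|_\infty\leq C\delta_k(s_j)$. The multipliers commute and are uniformly bounded, so for nonempty $I$,
\[
\Big\|\prod_{j\in I}\Delta^j_{k_j}\psi\Big\|_\infty\leq C\min_{j\in I}\delta_{k_j}(s_j)\leq C\prod_{j\in I}\delta_{k_j}(s_j)^{1/d}.
\]
Let $W_j$ be given by Lemma \ref{multlemma} for the window $J(s_j)$. Summing over the $k_j$ with \eqref{sums} yields
\begin{equation}\label{QI}
\|Q_I\psi\|_\infty\leq CL^{|I|},\qquad\|(1-W_j)Q_I\psi\|_\infty\leq CL^{|I|-1}\ \text{ if }j\in I.
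\end{equation}
In the second estimate the terms with $k_j\in J(s_j)$ are absent. If $j\notin I$ then $|I|\leq d-1$. So for all $j$ and all nonempty $I$,
\begin{equation}\label{WQI}
\|(1-W_j)Q_I\psi\|_\infty\leq CL^{d-1}.
\end{equation}

\emph{Step 2: a bounded symbol for $\psi$.} Let $P'=P_1\cdots P_{d-1}$ and $W'=W_1\cdots W_{d-1}$, and put
\[
\beta_s=(1-P')\psi+P'W'(\Phi_sb_d)+(1-W')P'Q_d\psi.
\]
Then
\[
\psi-\beta_s=P'\big[W'(\psi-\Phi_sb_d)+(1-W')P_d\psi\big].
\]
The bracket is in the range of $P_d$, so $\psi-\beta_s\in H^2$.

Each of the three terms of $\beta_s$ is bounded by $CL^{d-1}$. For the first, $1-P'$ is a signed sum of the $Q_I$ with $\varnothing\neq I\subset\{1,\dots,d-1\}$, and \eqref{QI} applies. For the second, use $\|P_jW_j\|\leq CL$. For the third, $P'Q_d$ is a signed sum of the $Q_I$ with $d\in I$, and
\[
1-W'=\sum_{j=1}^{d-1}W_1\cdots W_{j-1}(1-W_j),
\]
so \eqref{WQI} applies.

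\emph{Step 3: adding the pieces.} Write $d\mu(s)=\prod_jds_j/s_j$. By \eqref{kappafacts}, almost everywhere on $\T^d$,
\[
6^d\int\Phi_s^2\,d\mu(s)=1,\qquad\int|\Phi_s|\,d\mu(s)\leq2^d.
\]
Let $v$ be a trigonometric polynomial with $Pv=0$. Since $\Phi_s^2\phi-\Phi_s\beta_s\in H^2$,
\[
|\langle\Phi_s^2\phi,v\rangle|=|\langle\Phi_s\beta_s,v\rangle|\leq CL^{d-1}\|\Phi_sv\|_1.
\]
Integrating in $s$ and using Fubini's theorem on both sides gives $|\langle\phi,v\rangle|\leq CL^{d-1}\|v\|_1$. By the Hahn-Banach theorem there is $\beta$ with $\|\beta\|_\infty\leq CL^{d-1}$ and $\langle\phi-\beta,v\rangle=0$ for all such $v$. This means $\phi-\beta\in H^2$.
\end{proof}

For a $k\times k$ matrix valued inner function $\Theta$, let $\K_\Theta=H^2(\C^k)\ominus\Theta H^2(\C^k)$, and define $P_\Theta$ and $S_j$ as before. Theorem \ref{main} is the case $k=1$ of the following.

\begin{theorem}\label{mainfull}
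Let $\Theta$ be a $k\times k$ matrix valued inner function on $\D^d$ whose determinant is a rational inner function of degree at most $n$. If a bounded operator $X$ on $\K_\Theta$ commutes with $S_1,\dots,S_d$, there is a bounded holomorphic $k\times k$ matrix function $F$ such that
\[
XP_\Theta h=P_\Theta(Fh)\ \text{ for all }h\in H^2(\C^k),\qquad\|F\|_\infty\leq CL^{d-1}\|X\|.
\]
\end{theorem}

\begin{proof}
Let $f$ be the matrix whose columns are $XP_\Theta e_1,\dots,XP_\Theta e_k$, where the $e_i$ are the standard basis vectors. Since $P_\Theta z_j=S_jP_\Theta$, we have $XP_\Theta h=P_\Theta(fh)$ for polynomials $h$. Put $\phi=\Theta^*f$ on $\T^d$. As $P_\Theta=1-\Theta P\Theta^*$ on $H^2$, we get $P_\Theta(fh)=\Theta\Gamma_\phi h$. By Lemma \ref{slicelemma},
\[
\dist_j\phi\leq\|\Gamma_\phi\|\leq\|X\|.
\]
By Cramer's rule $(\det\Theta)\phi\in H^2$. Theorem \ref{nehari} gives $\beta$ with $\phi-\beta\in H^2$ and $\|\beta\|_\infty\leq CL^{d-1}\|X\|$. The function $F=\Theta\beta=f-\Theta(\phi-\beta)$ belongs to $H^2\cap L^\infty=H^\infty$ and has the same bound. Finally $P_\Theta(Fh)=P_\Theta(fh)=XP_\Theta h$ for polynomials $h$, and these are dense.
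\end{proof}

\section{Extension from a general hypersurface}\label{sec:general}

Here we prove Theorem \ref{generalthm}. Functions are now scalar, and the constants $C,c>0$ depend on $n$ and $d$. For a polynomial $R$, let $\|R\|$ be the sum of the moduli of its coefficients. This norm is submultiplicative.

\begin{lemma}\label{toruslemma}
Let $R$ have at most $d$ variables and degree at most $n$ in each. There are radii $r_j\in[c,1/2]$ such that $|R(w)|\geq c\|R\|$ whenever $|w_j|=r_j$ for all $j$.
\end{lemma}

\begin{proof}
Assume $\|R\|=1$. If $r_j=t^{(n+1)^j}$, distinct monomials have distinct orders in $t$. For small $t$ one term of $R$ therefore dominates, and $R$ has no zero on the torus. The same radii work for all nearby polynomials, and the unit sphere is compact.
\end{proof}

\begin{notation}\label{boxnotation}
For $z\in\D^d$ let $y_j(z)=1-|z_j|$, and let $p^*(z)$ be the norm of the polynomial
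\[
w\mapsto p(z_1+y_1(z)w_1,\dots,z_d+y_d(z)w_d).
\]
Thus $p^*>0$ and $|p|\leq p^*\leq C$. Put $\rho_j=y_j+p^*$. For a small $\epsilon=\epsilon(n,d)$, define the boxes
\[
U_a=\{z\in\D^d:|z_j-a_j|<\epsilon\rho_j(a)\text{ for all }j\}.
\]
\end{notation}

These boxes vary slowly. To see this, write $p(a+x)=\sum c_\alpha x^\alpha$, where $|c_\alpha|\leq C$. For $z\in U_a$ substitute $x_j=z_j-a_j+y_j(z)w_j$, which differs from $y_j(a)w_j$ by a polynomial of norm at most $2\epsilon\rho_j(a)$. This gives
\[
|p^*(z)-p^*(a)|\leq\sum_\alpha|c_\alpha|\big[(y(a)+2\epsilon\rho(a))^\alpha-y(a)^\alpha\big]\leq C\epsilon p^*(a),
\]
because the bracket is at most $C\epsilon(y(a)^\alpha+p^*(a))$. For small $\epsilon$ we conclude that
\begin{equation}\label{slow}
\tfrac12\rho_j(a)\leq\rho_j(z)\leq2\rho_j(a)\qquad(z\in U_a).
\end{equation}

\begin{lemma}\label{locallemma}
If $\epsilon$ is small and $[f]_p\leq1$, then for each $a\in\D^d$ there is $G_a$, holomorphic on $U_a$, with $|f-pG_a|\leq C$ there.
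\end{lemma}

\begin{proof}
Evaluate $y_j$, $\rho_j$ and $p^*$ at $a$. Let $I=\{j:y_j\leq\sqrt\epsilon\,p^*\}$, let $J$ be its complement, and write $z=(z_I,z_J)$. The polynomial $R(w)=p(a_I,a_J+y_Jw)$ has
\[
p^*\geq\|R\|\geq p^*-C\sqrt\epsilon\,p^*\geq p^*/2.
\]
Take radii $r_j$ for $R$ from Lemma \ref{toruslemma}, and let $\mathcal T$ be the torus $|\zeta_j-a_j|=r_jy_j$, $j\in J$. If $z\in U_a$, then $|z_j-a_j|\leq2\epsilon p^*$ for $j\in I$, and $|z_j-a_j|\leq2\sqrt\epsilon\,y_j\leq r_jy_j/2$ for $j\in J$. The derivatives of $p$ are bounded on $\D^d$, so for small $\epsilon$,
\[
cp^*\leq|p(z_I,\zeta)|\leq Cp^*\qquad(\zeta\in\mathcal T).
\]
Define
\[
G_a(z)=\int_{\mathcal T}\frac{f(z_I,\zeta)}{p(z_I,\zeta)}\prod_{j\in J}\frac{d\zeta_j}{2\pi i(\zeta_j-z_j)}.
\]
If $J$ is empty this means $G_a=f/p$, and we are done.

Otherwise fix $z_I$. Let $\Pi_j$ be the Riesz projections on $L^2(\mathcal T)$, with normalized measure, and let $\Pi$ be their product. The boundary values of $f-pG_a$ on $\mathcal T$ are $p\,(1-\Pi)(f/p)$. Each circle of $\mathcal T$ in the direction $j$ lies in a coordinate disk, on which $f\equiv u\pmod p$ with $|u|\leq1$. On that circle $(1-\Pi_j)(f/p)=(1-\Pi_j)(u/p)$, which has $L^2$ norm at most $C/p^*$. Hence
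\[
\|f-pG_a\|_{L^2(\mathcal T)}\leq Cp^*\sum_{j\in J}\|(1-\Pi_j)(f/p)\|_{L^2(\mathcal T)}\leq C.
\]
Cauchy's formula now bounds $f-pG_a$ on the polydisk of half the radii.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generalthm}]
We patch the $G_a$ smoothly and then correct the result. Fix $\epsilon$. By \eqref{slow} the usual Whitney construction applies (see H\"ormander \cite[Section 1.4]{Ho}): take a maximal family of points $a_\nu$ whose boxes, shrunk by a factor of $40$, are disjoint. We obtain a smooth partition of unity $\chi_\nu$ on $\D^d$, of bounded overlap, with $\chi_\nu$ supported in the half-size box at $a_\nu$ and
\[
|\dbar_I\chi_\nu|\leq C\prod_{j\in I}\rho_j^{-1},\qquad\text{where }\dbar_I=\prod_{j\in I}\frac{\partial}{\partial\bar z_j}.
\]
Let $G=\sum\chi_\nu G_{a_\nu}$. Then $|f-pG|\leq C$.

If $z$ is in the supports of $\chi_\nu$ and $\chi_\mu$, both boxes contain the polydisk with center $z$ and radii $\epsilon y_j(z)/4$. There $p\,(G_{a_\nu}-G_{a_\mu})$ is bounded, so Lemma \ref{toruslemma} and the maximum principle give $|G_{a_\nu}(z)-G_{a_\mu}(z)|\leq C/p^*(z)$. Since $\sum_\nu\dbar_I\chi_\nu=0$, it follows that
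\begin{equation}\label{dbarG}
|\dbar_IG|\leq\frac C{p^*}\prod_{j\in I}\frac1{y_j+p^*}\qquad(I\neq\varnothing).
\end{equation}

Let $N=n(d+1)+1$. The weighted Cauchy transform (compare Berndtsson-Andersson \cite{BA})
\[
Tu(z)=\frac1\pi\int_\D\Big(\frac{1-|\zeta|^2}{1-\bar\zeta z}\Big)^N\frac{u(\zeta)}{z-\zeta}\,dA(\zeta)
\]
satisfies $\dbar Tu=u$, because the weight is holomorphic in $z$ and equals $1$ at $z=\zeta$. Let $T_I$ act in each of the variables in $I$. Suppose $\zeta$ agrees with $z$ outside $I$, and put
\[
\Lambda=\prod_{j\in I}\frac{|1-\bar\zeta_jz_j|}{y_j(\zeta)}\geq1.
\]
As $|z_j-\zeta_j|+y_j(z)\leq2|1-\bar\zeta_jz_j|$, expanding $p$ about $\zeta$ shows that $p^*(z)\leq C\Lambda^np^*(\zeta)$. With $\eta=p^*(z)$, estimate \eqref{dbarG} becomes
\[
|\dbar_IG(\zeta)|\leq\frac{C\Lambda^{N-1}}\eta\prod_{j\in I}\frac1{y_j(\zeta)+\eta}.
\]
In one variable we have
\[
\int_\D\frac{1-|\zeta|}{|1-\bar\zeta z|}\,\frac{dA(\zeta)}{|z-\zeta|\,(1-|\zeta|+\eta)}\leq C\log\Big(2+\frac1\eta\Big).
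\]
Indeed, the disk $|\zeta-z|<(1-|z|)/2$ contributes at most $\pi$. Off that disk $|1-\bar\zeta z|\leq5|z-\zeta|$, and $(1-|\zeta|)|1-\bar\zeta z|^{-2}$ has mean at most $1$ on each circle $|\zeta|=r$. Therefore the integrals below converge absolutely, and
\begin{equation}\label{TI}
|T_I\dbar_IG|\leq\frac C{p^*}\Big(\log\Big(2+\frac1{p^*}\Big)\Big)^{|I|}.
\end{equation}

Set
\[
H=G+\sum_{I\neq\varnothing}(-1)^{|I|}T_I\dbar_IG.
\]
For $j\notin I$, the terms indexed by $I$ and $I\cup\{j\}$ have opposite signs and the same distributional derivative in $\bar z_j$, namely $T_I\dbar_{I\cup\{j\}}G$. (The empty set indexes the term $G$, and the estimates above justify the use of Fubini's theorem.) So $H$ is holomorphic. By \eqref{TI} and $|p|\leq p^*$, the function $F=f-pH$ has the stated growth.

Finally, we use the standard sublevel estimate $\sigma\{|R|<t\|R\|\}\leq Ct^c$ for polynomials of bounded degree. Applied to $R(\zeta)=p(s\zeta)$, $1/2\leq s<1$, it shows that $F\in H^r$ for all $r<\infty$.
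\end{proof}

\section{Applications to interpolation and the corona problem}\label{sec:apps}

\begin{proof}[Proof of Theorem \ref{pickthm}]
Assume $[f]_p\leq1$. By Theorem \ref{generalthm} we may replace $f$ by a congruent function in $H^2$. We claim that $\dist_j(\bar\theta f)\leq1$ for each $j$.

Along some sequence $r\to1$ we have $f(\cdot,r\zeta')\to f(\cdot,\zeta')$ in $H^2(\D)$ for almost every $\zeta'\in\T^{d-1}$. Fix such a $\zeta'$ with $q(0,\zeta')\neq0$. For $r$ near $1$,
\[
f(\cdot,r\zeta')=u_r+p(\cdot,r\zeta')h_r,
\]
with $u_r,h_r$ holomorphic on $\D$ and $|u_r|\leq1$. Passing to a subsequence, $u_r\to u$ locally uniformly. Then $h_r$ converges uniformly on every circle $|\lambda|=t<1$ missing the zeros of $p(\cdot,\zeta')$, and hence locally uniformly on $\D$. So $f(\cdot,\zeta')-u$ is divisible by the finite Blaschke product $\theta(\cdot,\zeta')$, necessarily with quotient in $H^2(\D)$. This proves the claim.

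Apply Theorem \ref{nehari} to $\phi=\bar\theta f$. The function $F=\theta\beta=f-\theta(\phi-\beta)$ is holomorphic, is congruent to $f$ modulo $p$, and has the required bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corona}]
Since $f$ and $\theta$ have no common zero, Cartan's theorem gives a holomorphic $u$ with $fu\equiv1\pmod p$. On each coordinate disk, Carleson's corona theorem \cite{Ca} gives $u_1$ with $|u_1|\leq C(\delta)$ and $fu_1\equiv1$. On that disk $u\equiv ufu_1\equiv u_1$, so $[u]_p\leq C(\delta)$. Let $G_1\equiv u$ be given by Theorem \ref{pickthm}. Then $G_2=(1-fG_1)/\theta$ is holomorphic.

For each $\zeta\in\T^d$, the function $\lambda\mapsto\theta(\lambda\zeta)$ is a finite Blaschke product. Hence $|G_2(\lambda\zeta)|\leq1+\|G_1\|_\infty$ for $\lambda\in\D$. By the maximum principle this bound holds throughout $\D^d$.
\end{proof}

\section{What goes wrong for other polynomials?}\label{sec:counter}

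The numerator of a rational inner function comes from a polynomial with no zeros on the polydisk by inverting all of the variables. Let us instead invert two of four. For $\delta>0$ the polynomial $(1-z_1z_2)(1-z_3z_4)+\delta$ has no zeros on $\D^4$, and inverting $z_2$ and $z_4$ leads to
\[
p_\delta=(z_1-z_2)(z_3-z_4)+\delta z_2z_4.
\]
We allow complex subscripts as well, and let $V_t$ be the zero set of $p_t$ in $\D^4$.

Fix an integer $M\geq1$, and set $K=4^M$ and $\delta=2^{-K}4^{-M}$. Define
\[
e_N(z,w)=\frac{z^N-w^N}{N(z-w)},\qquad f=\sum_{j=0}^Ke_{2^j}(z_1,z_2)\,e_{2^{K-j}}(z_3,z_4).
\]
In this section $C$ and $c$ are absolute constants.

\begin{prop}\label{counterprop}
\ 
\begin{enumerate}
\item For $t\neq0$ we have $|f|\leq CM+\log_2^+(\delta/|t|)$ on $V_t$.
\item If $F\in H^\infty(\D^4)$ equals $f$ on $V_\delta$, then $1+\|F\|_\infty\geq c\,2^M$.
\end{enumerate}
\end{prop}

\begin{proof}
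If $|w|\leq1/2$ then $|e_N(z,w)|\leq2/N$ on $\D^2$. So $|f|\leq4$ unless $|z_2|,|z_4|\geq1/2$. In that case put $x=|z_1-z_2|$ and $y=|z_3-z_4|$, so that $xy\geq|t|/4$ on $V_t$. Then
\[
|f|\leq\sum_{j=0}^K\min\Big(1,\frac2{2^jx}\Big)\min\Big(1,\frac2{2^{K-j}y}\Big)\leq C+\log_2^+\frac{2^{-K}}{xy}.
\]
Here the logarithm counts the terms in which both minima equal $1$, and the other terms are dominated by two geometric series. This proves (1).

For (2), let $A=\|F\|_\infty$, $N=2^j$ and $N'=2^{K-j}$. Let $F_j$ be the part of $F$ which is homogeneous of degree $N-1$ in $(z_1,z_2)$ and of degree $N'-1$ in $(z_3,z_4)$. It is obtained by averaging over rotations of the two pairs of variables, and these rotations preserve $V_\delta$. So
\[
H=F_j-e_N(z_1,z_2)\,e_{N'}(z_3,z_4)
\]
is bounded by $A+1$ on $\D^4$ and vanishes on $V_\delta$. By homogeneity it vanishes on the whole zero set of $p_\delta$ in $\C^4$, and
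\[
R(\lambda)=H(1+\lambda/N,\,1,\,1-\lambda/N',\,1)
\]
is bounded by $e^2(A+1)$ on $\D$. Since $\delta NN'=4^{-M}$, we have $R(2^{-M})=0$. By Schwarz's lemma,
\[
|F_j(1,1,1,1)-1|=|R(0)|\leq2^{-M}e^2(A+1).
\]
If the right side exceeds $1/2$ we are done. Otherwise $|F_j(1,1,1,1)|\geq1/2$ for every $j$. These numbers are $K+1$ different Taylor coefficients of $F(z,z,w,w)$, so Parseval's identity gives $A\geq\frac12\sqrt K=2^{M-1}$.
\end{proof}

In particular, already in four variables no bound depending only on the degree holds for general $p$.

\begin{proof}[Proof of Theorem \ref{counterthm}]
By Proposition \ref{counterprop}(1) and \eqref{kappafacts}, the function
\[
4\kappa_\delta(1-z_5)\,f(z_1,\dots,z_4)
\]
is bounded by $CM$ on $V$. Any extension of it to $\D^5$, restricted to $z_5=1-\delta$, agrees with $f$ on $V_\delta$. It therefore has norm at least $c\,2^M-1$. The bounded holomorphic functions on $V$ form a Banach space, and $M$ is arbitrary. By the open mapping theorem, restriction from $H^\infty(\D^5)$ does not map onto this space.
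\end{proof}

\section{Questions}\label{sec:questions}

For $d\geq3$ our bounds place the best constant in Theorem \ref{main} between $c\log n$ and $C(\log n)^{d-1}$.

\begin{question}
What is its true order of growth?
\end{question}

The example of Section \ref{sec:counter} needs two disjoint pairs of variables.

\begin{question}
If $p$ is any polynomial in three variables and $[f]_p<\infty$, is $f$ congruent to a bounded function?
\end{question}

Our proof integrates over a continuum of scales, so it does not preserve rationality.

\begin{question}
If $f$ is rational in Theorem \ref{pickthm}, can $F$ be taken rational, with a comparable bound?
\end{question}

\section*{Notational index}

\begin{center}
\begin{tabular}{|l|l|}\hline
Symbol & Defined in\\ \hline
$\theta$, $\K_\theta$, $P_\theta$, $S_j$ & Section 1\\
$\equiv$, $[f]_p$, coordinate disk & Notation \ref{picknotation}\\
$P_j$, $Q_j$, $Q_I$, $\dist_j$, $\Gamma_\phi$ & Notation \ref{projnotation}\\
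$L$, $\Delta_k^j$, $W_j$ & Section \ref{prelim}\\
$g_j$, $\kappa_s$, $\delta_k(s)$, $\Phi_s$ & \eqref{def:g}, \eqref{def:kappa}, \eqref{def:delta}, \eqref{def:Phi}\\
$y_j$, $p^*$, $\rho_j$, $U_a$ & Notation \ref{boxnotation}\\ \hline
\end{tabular}
\end{center}

\end{document}
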